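\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\dist}{dist}
\newcommand{\tmix}{{\rm t}_{\textsc{mix}}}
\newcommand{\tv}{\textsc{tv}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
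\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PU}{\mathrm{PU}}

\title{Cutoff at the dimension time for Kac's walk\\ and for random quantum circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Kac's random walk on $\SO(n)$ has a total-variation cutoff at time $\binom n2$, the dimension of the group, with a window $O(n^{2-c})$. Thus the trivial lower bound on its mixing time is sharp, and this remains true when the rotation planes are chosen with a bias. The result follows from a general criterion for walks with degenerate steps on high-dimensional rotation and unitary groups, which assumes neither conjugacy invariance nor a curvature bound for the walk. The same criterion shows that random quantum circuits on $q$ qubits reach the Haar measure, with a cutoff, after $4^q/9$ two-qubit gates or $4^q/4$ CNOT gates. The main step is a regularization estimate for the Fisher information, obtained by a non-adapted integration by parts.
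\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A sequence of Markov chains exhibits cutoff if its distance to equilibrium stays near its maximal value for a long time, and then collapses on a much shorter time scale. After four decades of case-by-case analysis following \cite{DS81}, general criteria have started to appear \cite{Sal25,PS26}. Fathi, Guillin, Labb\'e and Salez \cite{FGLS26} showed that the curvature hypothesis of \cite{Sal25} can be weakened to a gradient estimate with a prefactor. Their applications include:
\begin{enumerate}
\item[(A)] random walks on groups whose step distribution is \emph{comparable} to its conjugates;
\item[(B)] diffusions with degenerate noise, provided that the Fisher information is regularized in a \emph{short} time.
\end{enumerate}

This article is about walks in which the lack of invariance and the degeneracy of the noise are both too severe for such arguments. The basic example is \emph{Kac's walk} on $\SO(n)$ \cite{Kac56,Has70}. At each step, one picks a pair of coordinates at random and multiplies by a rotation of the corresponding plane through a uniform angle. This step distribution is singular with respect to almost all of its conjugates. Moreover, a step carries one continuous parameter, while the group has dimension $N=\binom n2$. The law at time $t$ is therefore carried by a null set when $t<N$. It also keeps a singular part, and hence an infinite relative entropy, at all later times.

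The mixing time of Kac's walk has a long history. Diaconis and Saloff-Coste \cite{DSC00} gave a bound exponential in $n^2$. The spectral gap is of order $1/n$ \cite{Jan02} and is known exactly \cite{Mas03,CCL03}. Oliveira \cite{Oli09} proved convergence in Wasserstein distance after $O(n^2\log n)$ steps. In total variation, a polynomial bound was obtained by Jiang \cite{Jia17}, and Pillai and Smith proved the bounds $O(n^4\log n)$ \cite{PiS18} and, recently, $O(n^2\log n)$ \cite{PiS26}. Cutoff is known for conjugacy-invariant variants, where characters are available \cite{Ros94,HJ17}, and for a single column of the matrix \cite{JM26}. For the walk itself, to our knowledge, both the order of the mixing time and the existence of a cutoff were open. We show that for some $c>0$, every $\varepsilon\in(0,1)$ and all large $n$,
\[
\binom n2\ \le\ \tmix(\varepsilon)\ \le\ \binom n2+n^{2-c}.
\]

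Behind this is a general principle (Theorem \ref{Th:Mixing}). If a walk equilibrates polynomials of low degree quickly, and if its successive steps move in nearly orthogonal directions, then it is mixed as soon as it has used slightly more parameters than the dimension of the group. The principle also gives cutoff for random quantum circuits. As a by-product, the parameter-counting lower bounds of \cite{Bar95,SMB04} on the size of an exact circuit are asymptotically attained by most unitaries.

\medskip
Here is the idea, in the case of Kac's walk. Varying the $s$-th angle moves the endpoint in a unit direction $v_s$ of the Lie algebra. To show that the law of the endpoint is nearly invariant, we want to write any prescribed direction $\xi$ as a combination of $v_1,\dots,v_t$, with coefficients that form a vector field of small divergence on the space of angles. The divergence vanishes if each coefficient depends only on earlier angles. The greedy choice of this kind leaves the residual $\prod_s(I-v_sv_s^{\mathsf T})\xi$, whose mean square decays only like $e^{-t/N}$; this is the rate that produces the logarithm in \cite{Oli09}. We use instead the matrices
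\[
Y_s\ =\ I-Nv_sv_s^{\mathsf T},
\]
which are large but centered, and we average $Y_{s_1}\cdots Y_{s_K}$ over distinct times taken \emph{in all orders}. The residual then has mean square about $(N/t)^K$, so the threshold is exactly $t=N$. The divergence no longer vanishes, but it is a polynomial of low degree in the $Y_s$. We bound its second moment by comparison with Gaussian matrices.

Differentiating in the angles is already central in \cite{Jia17,PiS18,PiS26}, the last of which develops a discrete Malliavin calculus. Integration by parts up to a small residual is in the spirit of \cite{HM06}. Sums over distinct or non-backtracking indices are a familiar tool for sample covariance matrices, see for example \cite{FS10,KV18}. The overall plan, a regularization estimate followed by a spectral argument, follows the treatment of hypoelliptic diffusions in \cite{FGLS26}. Apart from textbook facts, the general criterion uses one external result, the matrix concentration inequality of \cite{BBH23}. The applications also use the spectral gaps of \cite{Mas03,BHH16}.

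Section \ref{Sec:Results} describes the framework and states the results. All proofs are in Section \ref{Sec:Proofs}.

\section{The regularization approach to cutoff}\label{Sec:Results}

Let $G$ be either $\SO(n)$ or the projective unitary group $\PU(n)$, with Haar probability measure $\pi$, Lie algebra $\fg$ and dimension $N$. We equip $\fg$ with the opposite of the Killing form, and $G$ with the associated bi-invariant metric. The gradient $\nabla\phi(x)\in\fg$ is defined by $\langle\nabla\phi(x),\xi\rangle=\frac{d}{du}\phi(e^{u\xi}x)|_{u=0}$. For an operator $M$ on $\fg$, we write $|M|$ for its Hilbert--Schmidt norm, $\|M\|$ for its operator norm, and $g\cdot M:=\Ad_gM\Ad_g^{-1}$.

We consider random walks $X_t=g_1\cdots g_t$ with i.i.d.\ steps of the following form. A label $e$ is drawn from a finite set, with probabilities $(p_e)$. Given $e$, we set
\[
g\ =\ h\,y,
\]
where $h$ is Haar-distributed on a closed subgroup $H_e$, and $y$ is independent of $h$, with a law that may depend on $e$. In most examples $y=1$. We put
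\[
\tv(X_t):=\sup_A|\P(X_t\in A)-\pi(A)|,\qquad \tmix(\varepsilon):=\min\{t\ge0:\tv(X_t)\le\varepsilon\}.
\]
By invariance, starting elsewhere than at the identity would not change these quantities. Cutoff means that $\tmix(\varepsilon)/\tmix(1-\varepsilon)\to1$ for all $\varepsilon\in(0,1)$.

Our criterion involves two parameters. The first is a relaxation time at low frequencies. Let $\cP_k$ be the span of the eigenfunctions of $-\Delta$ with eigenvalue at most $k$, and define $\tau(k)\in[1,\infty]$ by
\[
1-\frac1{\tau(k)}\ :=\ \max_\rho\big\|\E[\rho(g)]\big\|,
\]
where $\rho$ ranges over the non-trivial irreducible unitary representations with Casimir eigenvalue at most $k$. By the Peter--Weyl theorem, the right-hand side is the $L^2$ norm of the transition operator, and of its adjoint, on the mean-zero functions in $\cP_k$.

The second parameter measures the overlap between different steps. Fix an integer $r\ge1$. For each $e$, choose an $r$-dimensional subspace $V_e$ of the Lie algebra of $H_e$, and let $\Pi_e$ be the orthogonal projection onto it. One should think of $V_e$ as the new directions brought by a step. We set
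\[
D_-:=\E[h\cdot\Pi_e],\qquad D_+:=\E[y^{-1}\cdot\Pi_e],\qquad \zeta:=\frac2r\,\tau(4)\,|D_-|\,|D_+|.
\]
One small subspace of operators needs separate attention. For a traceless $n\times n$ matrix $S$, real symmetric if $G=\SO(n)$ and Hermitian if $G=\PU(n)$, let $\hat S\xi$ be the orthogonal projection of $S\xi+\xi S$ onto $\fg$. We denote by $\cS_0$ the space of all operators $\hat S$, and by $\sP_0$ the orthogonal projection onto $\cS_0$.

\begin{assumption}\label{Ass}
The walk depends on $n\to\infty$, while $r$ is fixed. For some $\delta=\delta_n\in(0,1]$, and with $\ell:=\delta^{-1}\log n$, we have:
\begin{enumerate}
\item (Low-frequency relaxation) $\ell^{\sfa}\,\tau(\ell^{\sfa})\le N$;
\item (Overlap in $\cS_0$) $\tau(4)\,|\sP_0D_-|\,|\sP_0D_+|\le\ell^2/n$.
\end{enumerate}
\end{assumption}

Here $\sfa$ is the numerical constant of the next statement, which is our main estimate. We write $\|\cdot\|_1$ for the total mass norm of a signed measure.

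\begin{theorem}[Fisher information regularization]\label{Th:Fisher}
There are positive numerical constants $\sfb$ and $\sfa\ge\sfb+4$ such that the following holds. Under Assumption \ref{Ass}, let $t:=\lceil(1+\delta)(1+\zeta)N/r\rceil$. Then, for large $n$, there is a positive $C^1$ function $f$ on $G$ with
\[
\|\Law(X_t)-f\pi\|_1\ =\ o(1)\qquad\text{and}\qquad\int\frac{|\nabla f|^2}{f}\,d\pi\ \le\ \ell^{\sfb}.
\]
\end{theorem}

\begin{theorem}[Mixing at the dimension time]\label{Th:Mixing}
Under Assumption \ref{Ass}, for every $\varepsilon\in(0,1)$ and all large $n$,
\[
\tmix(\varepsilon)\ \le\ (1+2\delta)(1+\zeta)\,\frac Nr.
\]
\end{theorem}

In particular, if $\delta,\zeta\to0$ and if the law of the walk remains singular up to time $(1-o(1))N/r$, then there is a cutoff at time $N/r$.

\subsection{Kac's walk on the rotation group}

Let $G=\SO(n)$. The labels are the pairs $e=\{i,j\}$, the subgroup $H_e$ consists of the rotations of the $(i,j)$ coordinate plane, and $y=1$. Kac's walk corresponds to $p_e=1/N$. As was done for random transpositions in \cite{FGLS26}, we allow the pairs to be chosen with a bias.

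\begin{corollary}[Cutoff for Kac's walk]\label{Cor:Kac}
There is a numerical constant $c>0$ such that, if $\max_ep_e\le n^c\min_ep_e$, then for every $\varepsilon\in(0,1)$ and all large $n$,
\[
\binom n2\ \le\ \tmix(\varepsilon)\ \le\ \binom n2+n^{2-c}.
\]
\end{corollary}

The location of the cutoff does not depend on the bias. Note also that a positive fraction of the coordinate planes have never been used when the walk mixes.

\subsection{Random quantum circuits}

Let $G=\PU(2^q)$ act on $q$ qubits, so that $N=4^q-1$. At each step, an ordered pair of distinct qubits is chosen uniformly, and a gate is applied to it. We consider two models:
\begin{enumerate}
\item (Haar gates) the gate is Haar-distributed on $\PU(4)$, and we set $r=9$;
\item (CNOT gates) the gate is a CNOT, preceded and followed by independent Haar-distributed one-qubit gates on both qubits, and we set $r=4$.
\end{enumerate}

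\begin{corollary}[Cutoff for random circuits]\label{Cor:Circuits}
There is a numerical constant $C$ such that, in both models, for every $\varepsilon\in(0,1)$ and all large $q$,
\[
\frac{4^q-3q-1}{r}\ \le\ \tmix(\varepsilon)\ \le\ \Big(1+\frac C{\sqrt q}\Big)\frac{4^q}r.
\]
In particular, with probability tending to one, a Haar-distributed unitary on $q$ qubits can be implemented exactly, up to a phase, by $(1+o(1))4^q/9$ two-qubit gates. It can also be implemented by $(1+o(1))4^q/4$ CNOT gates together with one-qubit gates.
\end{corollary}

The lower bounds are the parameter counts of \cite{Bar95,SMB04}. For comparison, the constructions of \cite{SBM06} and \cite{KA24} use about $\frac{23}{48}4^q$ and $\frac{22}{48}4^q$ CNOT gates. They are explicit and apply to every unitary, whereas our statement is non-constructive and concerns most unitaries. Linear growth of the dimension of the set of reachable unitaries was proved in \cite{HFKEY22}.

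\begin{remark}[What is not proved here]
We have not optimized the exponents, and we do not identify the true cutoff windows. For Haar gates between nearest neighbors on a line, the proof of Corollary \ref{Cor:Circuits} only gives $\zeta=O(1)$. This shows that the mixing time is of order $4^q$, but it does not give cutoff.
\end{remark}

\section{Proofs}\label{Sec:Proofs}

We first collect three facts about $G$. Throughout, $n$ is large and $\cB$ is an orthonormal basis of $\fg$.

First, our normalization means that $|\ad_\xi|=|\xi|$, that the adjoint representation has Casimir eigenvalue $1$, and that $G$ has Ricci curvature $1/4$. By the triangle inequality for $w\mapsto(\sum_{\xi\in\cB}|d\rho(\xi)w|^2)^{1/2}$, the square root of the largest Casimir eigenvalue is subadditive under tensor products. Hence
\begin{equation}\label{Eq:Casimir}
\fg^{\otimes j}\text{ has Casimir eigenvalues at most }j^2,\qquad \cP_k\cdot\cP_k\subset\cP_{4k}.
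\end{equation}

Second, let $\cS$ be the space of traceless symmetric operators on $\fg$. For $n\ge9$, it classically splits into three absolutely irreducible, pairwise non-isomorphic representations, $\cS=\cS_0\oplus\cS_1\oplus\cS_2$. Their dimensions $d_0,d_1,d_2$ are
\[
\tfrac{(n-1)(n+2)}2,\quad\tbinom n4,\quad\tfrac{n(n+1)(n+2)(n-3)}{12}
\qquad\text{and}\qquad
n^2-1,\quad\tfrac{n^2(n+1)(n-3)}4,\quad\tfrac{n^2(n-1)(n+3)}4
\]
for $\SO(n)$ and $\PU(n)$ respectively. In both cases $d_0\ge N$, while $d_1$ and $d_2$ are of order $N^2$. We write $\sP_\alpha$ for the orthogonal projection onto $\cS_\alpha$. If $S$ is traceless with eigenvalues $(x_i)$, then $\|\hat S\|\le2\max|x_i|$. Diagonalizing $S$ also gives $|\hat S|^2\ge\sum_{i<j}(x_i+x_j)^2=(n-2)\sum x_i^2$. Therefore every orthogonal projection $\Pi$ of rank $r$ satisfies
\begin{equation}\label{Eq:Small}
|\sP_0\Pi|\ =\ \sup_{S\neq0}\frac{\tr(\Pi\hat S)}{|\hat S|}\ \le\ \frac{2r}{\sqrt{n-2}}.
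\end{equation}

Third, for any operator $M$ on $\fg$, we set
\begin{equation}\label{Eq:Beta}
\beta(M):=\sum_{\xi\in\cB}[\xi,M\xi]\in\fg,\qquad\text{so that}\qquad\langle\beta(M),\xi\rangle=-\tr(M\ad_\xi).
\end{equation}
Thus $\beta$ is the adjoint of the isometry $\xi\mapsto\ad_\xi$. It is equivariant, it satisfies $|\beta(M)|\le|M|$, and it vanishes on symmetric operators. We extend it complex-linearly.

\subsection{Fisher information regularization}

In this subsection, Assumption \ref{Ass} is in force and $t$ is as in Theorem \ref{Th:Fisher}. The letter $C$ denotes constants that depend only on $r$. We write $A\lesssim B$ if $A\le\ell^{C_0}B$ for large $n$, where $C_0$ is a numerical constant that does not depend on $\sfa$. At the end, $\sfa$ will be chosen larger than all these exponents. For now we only require $\sfa\ge40$, so that
\[
\log n\ \le\ \ell\ \le\ n^{1/20},\qquad \delta\ \ge\ 1/\ell.
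\]
Since $|D_\pm|\le\sqrt r$, we have $\zeta\le2\tau(4)\le2N$, and thus $N/r\le t\le CN^2$.

\subsubsection{An approximate inverse of the Jacobian}

Let $(e_s,h_s,y_s)$ describe the $s$-th step, and let $u_{e,1},\dots,u_{e,r}$ be an orthonormal basis of $V_e$. For $s\le t$ and $i\le r$, set
\[
v_{s,i}:=\Ad_{X_{s-1}h_s}u_{e_s,i},\qquad Q_s:=\sum_{i=1}^rv_{s,i}v_{s,i}^{\mathsf T}=(X_{s-1}h_s)\cdot\Pi_{e_s},\qquad Y_s:=I-\frac NrQ_s.
\]
Then $Y_s\in\cS$ and $|Y_s|\le N$. Let $\partial_{s,i}$ be the derivative along the flow $h_s\mapsto h_s\exp(\epsilon u_{e_s,i})$, all other variables being fixed. This flow preserves the underlying probability measure, so $\E[\partial_{s,i}F]=0$ for smooth $F$. It leaves $v_{s,i}$ unchanged, and it multiplies $X_{s'}$ on the left by $\exp(\epsilon v_{s,i})$ for $s'\ge s$. Hence
\begin{equation}\label{Eq:Derivatives}
\partial_{s,i}\,\phi(X_t)=\langle\nabla\phi(X_t),v_{s,i}\rangle,\qquad
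\partial_{s,i}Y_{s'}=\mathbf 1_{s'\ge s}\,[\ad_{v_{s,i}},Y_{s'}],\qquad
\partial_{s,i}v_{s,i}=0.
\end{equation}

We fix
\[
K:=\lceil200\,\ell\rceil,\qquad m:=\lceil5K\,\tau(16K^2)\log N\rceil.
\]
A tuple of times in $\{1,\dots,t\}$ is called \emph{separated} if any two of its entries differ by more than $2m$. By Assumption \ref{Ass}, $K^2m\le C\ell^{4-\sfa}N=o(t)$, so at least half of all $K$-tuples are separated. Let $w_k$ be the law of the first $k$ entries of a uniformly chosen separated $K$-tuple. It is a symmetric function of $\bs=(s_1,\dots,s_k)$, supported on separated tuples, and bounded by $2t^{-k}$. We define
\[
A_s:=\frac Nr\sum_{k=1}^K\ \sum_{\bs:\,s_k=s}w_k(\bs)\,Y_{s_1}\cdots Y_{s_{k-1}},\qquad
R:=\sum_{\bs}w_K(\bs)\,Y_{s_1}\cdots Y_{s_K}.
\]
Averaging the telescoping identity $\sum_{k=1}^KY_{s_1}\cdots Y_{s_{k-1}}(I-Y_{s_k})=I-Y_{s_1}\cdots Y_{s_K}$ gives
\begin{equation}\label{Eq:Inverse}
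\sum_{s=1}^tA_sQ_s\ =\ I-R.
\end{equation}
The corresponding divergence is the random vector
\[
W\ :=\ \sum_{s,i}(\partial_{s,i}A_s)\,v_{s,i}.
\]
Computing $\beta$ in a basis that contains $v_{s,1},\dots,v_{s,r}$, we see that $\sum_i[v_{s,i},Mv_{s,i}]=\beta(MQ_s)$ for every $M$. By \eqref{Eq:Derivatives}, it follows that
\begin{equation}\label{Eq:W}
W=\sum_{1\le j<k\le K}\sum_{\bs}w_k(\bs)\,\mathbf 1_{s_j>s_k}\,Y_{s_1}\cdots Y_{s_{j-1}}\Big(\beta(Y_{s_j}M_{j,\bs})-Y_{s_j}\beta(M_{j,\bs})\Big),
\end{equation}
where $M_{j,\bs}:=Y_{s_{j+1}}\cdots Y_{s_{k-1}}(I-Y_{s_k})$. Most of the work goes into the following bounds.

\begin{proposition}[Second moments]\label{Prop:Moments}
We have $\E|R|^2\le N^{-19}$, $\max_s\E|A_s|^2\lesssim N$ and $\E|W|^2\lesssim1$.
\end{proposition}

These norms do not change if the whole trajectory is multiplied on the left by an element of $G$. Until Proposition \ref{Prop:Moments} is proved, we therefore start the walk from an independent Haar-distributed point $X_0$. The sequence $(Y_s)$ is then stationary and its law is $G$-invariant. It is centered, because $\cS$ has no non-zero invariant vector.

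\subsubsection{Comparison with Gaussian matrices}

By Schur's lemma, the covariance between $Y_s$ and $Y_{s'}$, seen as an operator on $\cS$, is
\[
\E[Y_s\otimes Y_{s'}]=\sum_{\alpha=0}^2\frac{c_\alpha(s'-s)}{d_\alpha}\,\sP_\alpha,\qquad\text{where}\quad c_\alpha(s'-s):=\E\langle\sP_\alpha Y_s,\sP_\alpha Y_{s'}\rangle.
\]
The functions $c_\alpha$ are even. We set
\[
\bar c_\alpha:=\sum_{j\in\Z}|c_\alpha(j)|,\qquad\sigma_\alpha^2:=\frac{\bar c_\alpha}{tN},\qquad\nu_\alpha^2:=\frac{\bar c_\alpha}{t\,d_\alpha},\qquad\sigma^2:=\sigma_0^2+\sigma_1^2+\sigma_2^2.
\]

\begin{lemma}[Covariances]\label{Lem:Cov}
We have $\sigma\le1-\delta/4$, $\ \nu_0^2\le\sigma_0^2\le C\ell^2/n$, and $\nu_1^2,\nu_2^2\le C/N$.
\end{lemma}

\begin{proof}
Let $j\ge1$. Acting by $X_s^{-1}$ turns $Q_s$ into $y_s^{-1}\cdot\Pi_{e_s}$, and $Q_{s+j}$ into $(g_{s+1}\cdots g_{s+j-1}h_{s+j})\cdot\Pi_{e_{s+j}}$. By independence of the steps,
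\[
c_\alpha(j)=(N/r)^2\,\langle\sP_\alpha D_+,\mathsf T^{j-1}\sP_\alpha D_-\rangle,\qquad\text{where}\quad\mathsf TM:=\E[g\cdot M].
\]
By \eqref{Eq:Casimir}, the norm of $\mathsf T$ on $\cS$ is at most $1-1/\tau(4)$. Thus
\[
\bar c_\alpha\ \le\ (N/r)^2\Big(\E|\sP_\alpha\Pi_e|^2+2\tau(4)\,|\sP_\alpha D_-|\,|\sP_\alpha D_+|\Big).
\]
Summing over $\alpha$ and using the Cauchy--Schwarz inequality, we get $\sum_\alpha\bar c_\alpha\le(1+\zeta)N^2/r$. By the choice of $t$, this gives $\sigma\le(1+\delta)^{-1/2}\le1-\delta/4$. The bound on $\sigma_0^2$ follows from \eqref{Eq:Small} and the second part of Assumption \ref{Ass}. The remaining bounds follow from $\nu_\alpha^2=N\sigma_\alpha^2/d_\alpha$.
\end{proof}

Take an orthonormal basis of each $\cS_\alpha$ and multiply it by $\nu_\alpha$. We denote the resulting family by $(J_\gamma)$, and we write $\gamma\in\alpha$ for the indices coming from $\cS_\alpha$. The operator $\sum_{\gamma\in\alpha}J_\gamma^2$ is symmetric and invariant, hence scalar. Taking its trace gives
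\begin{equation}\label{Eq:Isotropy}
\sum_{\gamma\in\alpha}J_\gamma^2\ =\ \sigma_\alpha^2\,I.
\end{equation}
Let $(z_{s,\gamma})$ be independent standard complex Gaussian variables, and for $\theta\in\R$ set
\[
Z_s:=\sqrt t\,\sum_\gamma z_{s,\gamma}J_\gamma,\qquad Z(\theta):=\frac1t\sum_{s=1}^te^{\ii\theta s}Z_s.
\]
Each $Z(\theta)$ is a complex symmetric matrix, distributed as $Z:=\sum_\gamma z_{1,\gamma}J_\gamma$.

\begin{lemma}[Gaussian domination]\label{Lem:Domination}
Let $1\le k\le K$ and $\theta\in\R^k$. Let $w$ be a symmetric complex function of $\bs\in\{1,\dots,t\}^k$, supported on separated tuples, with $|w|\le2t^{-k}$. Let $\Phi$ be a $k$-linear map from the complexification of $\cS$ to a Hilbert space, with $|\Phi(M_1,\dots,M_k)|\le|M_1|\cdots|M_k|$. Then
\[
\E\Big|\sum_\bs w(\bs)\,e^{\ii\theta\cdot\bs}\,\Phi(Y_{s_1},\dots,Y_{s_k})\Big|^2\ \le\ 4\,\E\big|\Phi(Z(\theta_1),\dots,Z(\theta_k))\big|^2+N^{-20}.
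\]
\end{lemma}

\begin{proof}
\emph{Step 1: factorization.} Fix two separated tuples $\bs$ and $\bs'$, and pair $s_i$ with $s'_j$ whenever $|s_i-s'_j|\le m$. By separation, each entry has at most one partner. The $2k$ times thus split into clusters of size one or two. Times in different clusters differ by more than $m$, so clusters do not interlace.

Let $u$ be the last time of the earliest cluster. The tensor product of the $Y$'s in that cluster is determined by $X_0$ and the first $u$ steps. The tensor product of all the other $Y$'s has the form
\[
\rho(X_u)\,\rho(g_{u+1}\cdots g_{u+m})\,\Theta,
\]
where $\rho$ is a tensor power of $\cS$ and $\Theta$ depends only on the steps after time $u+m$. By \eqref{Eq:Casimir}, the Casimir eigenvalues of $\rho$ are at most $16K^2$. Hence $\E[\rho(g_{u+1}\cdots g_{u+m})]$ is within $e^{-m/\tau(16K^2)}\le N^{-5K}$ of the projection onto invariant vectors. Applied to $\E[\Theta]$, this projection gives the stationary expectation of the tensor product in question, which is fixed by $\rho(X_u)$. Repeating the argument for the next clusters, we find that
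\[
\E\big[Y_{s_1}\otimes\dots\otimes Y_{s_k}\otimes Y_{s'_1}\otimes\dots\otimes Y_{s'_k}\big]
\]
is within $2kN^{2k-5K}$ of the tensor product of the expectations of the clusters. A singleton has expectation zero. So this tensor product equals
\begin{equation}\label{Eq:Wick}
\sum_{\varpi\in\mathfrak S_k}\ \bigotimes_{i=1}^k\cC(s_i,s'_{\varpi(i)}),\qquad\text{where}\quad\cC(s,s'):=\mathbf 1_{|s-s'|\le m}\,\E[Y_s\otimes Y_{s'}]
\end{equation}
and each factor occupies the slots of its two arguments. At most one term of this sum is non-zero.

The linear form on $\cS^{\otimes2k}$ induced by $\langle\Phi(\cdot),\Phi(\cdot)\rangle$ has norm at most $(\dim\cS)^k\le N^{2k}$, and $\sum|w|\le2$. Replacing the true moments by \eqref{Eq:Wick} therefore changes the left-hand side of the lemma by at most $8KN^{-K}\le N^{-20}$.

\emph{Step 2: comparison of covariances.} In the rest of the proof we may take $\Phi$ scalar, by working one coordinate at a time. Put $\mathcal H:=\C^t\otimes\cS$. Let $\Psi\in\mathcal H^{\otimes k}$ be the symmetrization of the tensor of coefficients $w(\bs)e^{\ii\theta\cdot\bs}\Phi$. View $\cC$ as a real self-adjoint operator on $\mathcal H$. The quantity obtained in Step 1 is $k!\,\langle\Psi,\cC^{\otimes k}\Psi\rangle$.

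The operator $\cC$ preserves each $\C^t\otimes\cS_\alpha$, and its norm there is at most $\bar c_\alpha/d_\alpha$, by the bound on its row sums. Let $\bar\cC$ be the operator equal to the scalar $\bar c_\alpha/d_\alpha$ on that subspace. Then $\cC^{\otimes k}\le\bar\cC^{\otimes k}$. Since $\bar\cC$ is the covariance of $(Z_s)_{s\le t}$, Wick's formula for complex Gaussian variables gives
\[
k!\,\langle\Psi,\cC^{\otimes k}\Psi\rangle\ \le\ k!\,\langle\Psi,\bar\cC^{\otimes k}\Psi\rangle\ =\ \E\Big|\sum_\bs w(\bs)\,e^{\ii\theta\cdot\bs}\,\Phi(Z_{s_1},\dots,Z_{s_k})\Big|^2.
\]

\emph{Step 3: removing the weights.} Group the terms according to the multiset $\{s_1,\dots,s_k\}$. Different groups are orthogonal in $L^2$, because the joint law is unchanged when each $Z_s$ is multiplied by its own phase. Since $w$ is constant on each group, replacing it by $2t^{-k}$ on all tuples can only increase the second moment. The sum then becomes $2\Phi(Z(\theta_1),\dots,Z(\theta_k))$.
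\end{proof}

\subsubsection{Estimates on the Gaussian model}

We use the following result of Bandeira, Boedihardjo and van Handel \cite[Theorem 2.1]{BBH23}. Their statement has a parameter $\sigma_*\le\nu$ in front of $x$, which we have replaced by $\nu$.

\begin{theorem}[\cite{BBH23}]\label{Th:BBH}
Let $B_0,B_1,\dots$ be finitely many self-adjoint $d\times d$ matrices. Let $H=B_0+\sum_{i\ge1}\eta_iB_i$ with independent standard real Gaussian variables $\eta_i$, and let $H_{\rm free}=B_0\otimes1+\sum_{i\ge1}B_i\otimes\mathsf s_i$ with a free standard semicircular family $(\mathsf s_i)$. Set $\varsigma^2=\|\sum_{i\ge1}B_i^2\|$ and $\nu^2=\sup_{|M|\le1}\sum_{i\ge1}|\tr(B_iM)|^2$. Then, for every $x\ge0$, with probability at least $1-e^{-x^2}$, every eigenvalue of $H$ lies within distance
\[
C\big(\sqrt{\varsigma\nu}\,(\log d)^{3/4}+\nu x\big)
\]
of the spectrum of $H_{\rm free}$, where $C$ is a numerical constant.
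\end{theorem}

\begin{lemma}[Decay of powers]\label{Lem:Powers}
Let $\varrho:=1-\delta/8$. With probability at least $1-e^{-\sqrt n/2}$,
\[
\forall j\ge0,\qquad\|Z^j\|\ \le\ 256\,\delta^{-2}\varrho^j.
\]
\end{lemma}

\begin{proof}
Replacing the real and imaginary parts of the Gaussian variables by free semicircular elements turns $Z$ into $Z_{\rm free}=\sum_\gamma J_\gamma\otimes\mathsf c_\gamma$, with free circular elements $\mathsf c_\gamma$. These can be realized on the full Fock space as $\mathsf c_\gamma=l_\gamma+\tilde l_\gamma^*$, where $l_\gamma,\tilde l_\gamma$ are the creation operators of an orthonormal family. Thus $Z_{\rm free}=L+\tilde L^*$, with $L=\sum J_\gamma\otimes l_\gamma$ and $\tilde L=\sum J_\gamma\otimes\tilde l_\gamma$. We have $\tilde L^*L=0$, and $L^*L=\tilde L^*\tilde L=\sigma^2$ by \eqref{Eq:Isotropy}. Therefore
\[
Z_{\rm free}^j=\sum_{i=0}^jL^i(\tilde L^*)^{j-i}\qquad\text{and}\qquad\|Z_{\rm free}^j\|\le(j+1)\sigma^j.
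\]
Summing the Neumann series gives $\|(z-Z_{\rm free})^{-1}\|\le|z|(|z|-\sigma)^{-2}\le64\delta^{-2}$ for $|z|\ge\varrho$.

We apply Theorem \ref{Th:BBH} to
\[
H=\begin{pmatrix}0&z-Z\\ \bar z-Z^*&0\end{pmatrix},
\]
whose eigenvalues are plus and minus the singular values of $z-Z$. Here $\varsigma=\sigma\le1$. The matrices $B_i$, $i\ge1$, are orthogonal, so $\nu=\max_\alpha\nu_\alpha\le C\ell/\sqrt n$. With $x=n^{1/4}$, the distance in Theorem \ref{Th:BBH} is at most $C\ell^2n^{-1/4}=o(\delta^2)$.

We take a union bound over $z=0$ and over a $(\delta^2/256)$-net of the annulus $\varrho\le|z|\le4$, which has at most $Cn$ points. With the announced probability, $\|Z\|\le3$, and the least singular value of $z-Z$ is at least $\delta^2/128$ on the net. It is then at least $\delta^2/256$ for all $|z|\ge\varrho$. Cauchy's formula on the circle $|z|=\varrho$ concludes the proof.
\end{proof}

Call a \emph{word} a product $Z(\theta_1)\cdots Z(\theta_k)$ with $k\le K$, in which at most two of the $\theta_j$ are non-zero. A word involves at most three matrices. On the event that all of them satisfy the conclusion of Lemma \ref{Lem:Powers},
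\begin{equation}\label{Eq:Subwords}
\text{every product of consecutive letters has operator norm at most }(256\,\delta^{-2})^5\lesssim1.
\end{equation}
The complementary event is negligible. Indeed, $\E|Z|^2\le N$, so $\E(1+|Z|)^{4K}\le(CKN)^{2K}\le e^{C\ell^2}$. By the Cauchy--Schwarz inequality, the complement contributes at most $e^{C\ell^2-\sqrt n/4}\le N^{-20}$ to the expectation of any quantity bounded by $N^2(1+\max_j|Z(\theta_j)|)^{2K}$. We use this without further mention.

The next lemma gains a factor $N$ over the trivial bound $|\beta(M)|^2\le N\|M\|^2$. This is the cancellation that makes the divergence small.

\begin{lemma}[Cancellation in the bracket]\label{Lem:Bracket}
Every word $M$ satisfies $\E|\beta(M)|^2\lesssim1$.
\end{lemma}

\begin{proof}
Words of length $k\le1$ are symmetric, so that $\beta(M)=0$. Let $k\ge2$ and $\xi\in\cB$, and put $F:=\tr(M\ad_\xi)$. By \eqref{Eq:Beta}, it suffices to show that $\E|F|^2\lesssim1/N$.

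The function $F$ is a homogeneous holomorphic polynomial of degree $k$ in the variables $z_{s,\gamma}$. Since monomials are orthogonal, the second moments of its second derivatives add up to $k(k-1)\,\E|F|^2$. Moreover $\partial Z(\theta)/\partial z_{s,\gamma}=t^{-1/2}e^{\ii\theta s}J_\gamma$. Each second derivative is a sum of $k(k-1)$ terms, so the Cauchy--Schwarz inequality gives
\[
\E|F|^2\ \le\ 2\sum_{1\le i<j\le k}\ \sum_{\gamma,\gamma'}\E\big|\tr(J_\gamma M_2J_{\gamma'}U)\big|^2,\qquad U:=M_3\ad_\xi M_1.
\]
Here $M_1,M_2,M_3$ are the products of the letters before, between and after positions $i$ and $j$. Note that $|U|\le\|M_1\|\,\|M_3\|$. Using Bessel's inequality in $\gamma$, and then \eqref{Eq:Isotropy},
\[
\sum_{\gamma\in\alpha,\,\gamma'\in\alpha'}\big|\tr(J_\gamma M_2J_{\gamma'}U)\big|^2\ \le\ \nu_\alpha^2\sum_{\gamma'\in\alpha'}|M_2J_{\gamma'}U|^2\ \le\ \nu_\alpha^2\,\sigma_{\alpha'}^2\,\|M_2\|^2\,|U|^2.
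\]
Using Bessel's inequality in $\gamma'$ instead gives the same bound with $\alpha$ and $\alpha'$ exchanged. By Lemma \ref{Lem:Cov}, the better of the two prefactors is at most $C/N$ if $(\alpha,\alpha')\ne(0,0)$, and at most $C\ell^4/n^2$ otherwise. In all cases it is $\lesssim1/N$, and we conclude by \eqref{Eq:Subwords}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Moments}]
We apply Lemma \ref{Lem:Domination} to the product map $\Phi(M_1,\dots,M_k)=M_1\cdots M_k$. Since $\varrho^{2K}\le n^{-50}\le N^{-25}$, Lemma \ref{Lem:Powers} gives
\[
\E|R|^2\ \le\ 4\,\E|Z^K|^2+N^{-20}\ \le\ CN\delta^{-4}\varrho^{2K}+5N^{-20}\ \le\ N^{-19}.
\]
For fixed $s$, the weights $t\,w_k(\,\cdot\,,s)$ satisfy the hypotheses of Lemma \ref{Lem:Domination} in $k-1$ variables, and $N/(rt)\le1$. The same argument therefore gives $\E|A_s|^2\lesssim N$.

For $W$, we remove the time ordering in \eqref{Eq:W} by writing
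\[
\mathbf 1_{s_j>s_k}=\int_0^{2\pi}e^{\ii\theta(s_j-s_k)}\,\mathsf d(\theta)\,d\theta,\qquad\mathsf d(\theta):=\frac1{2\pi}\sum_{u=1}^te^{-\ii u\theta},\qquad\int_0^{2\pi}|\mathsf d|\le C\log t\lesssim1.
\]
Fix $j$, $k$ and $\theta$, and expand the factor $I-Y_{s_k}$. In the part coming from $I$, we sum over $s_k$ first. This produces the weight $\sum_{s_k}w_k(\bs)e^{-\ii\theta s_k}$, which is symmetric in the other $k-1$ variables, supported on separated tuples, and bounded by $2t^{-(k-1)}$. We thus obtain four sums of the form considered in Lemma \ref{Lem:Domination}. Each has at most two non-zero phases, and
\[
\Phi(M_1,\dots,M_{k'})=M_1\cdots M_b\,\beta(M_{b+1}\cdots M_{k'}),\qquad k'\in\{k-1,k\},\quad b\in\{j-1,j\}.
\]
By Lemma \ref{Lem:Domination}, \eqref{Eq:Subwords} and Lemma \ref{Lem:Bracket}, each of these sums has second moment $\lesssim1$. There are at most $K^2\lesssim1$ pairs $(j,k)$, so Minkowski's inequality gives $\E|W|^2\lesssim1$.
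\end{proof}

\subsubsection{Proof of Theorem \ref{Th:Fisher}}

We return to $X_0=1$, and first bound the derivatives of $R$. Along the flow that defines $\partial_{s,i}$, each $Y_{s'}$ is either constant or conjugated by $\exp(\epsilon\ad_{v_{s,i}})$, and $\|\ad_{v_{s,i}}\|\le1$. Hence $R$ is a finite trigonometric sum in $\epsilon$, with frequencies in $[-2K,2K]$. By Parseval's identity, the long-time average of $|\partial_{s,i}R|^2$ along the flow is at most $4K^2$ times that of $|R|^2$. Since the flow preserves the measure,
\begin{equation}\label{Eq:DR}
\E|\partial_{s,i}R|^2\ \le\ 4K^2N^{-19}.
\end{equation}

\medskip\noindent\emph{Integration by parts.} Fix a smooth function $\psi\colon\R_+\to[0,1]$, equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$. Set
\[
\chi:=\psi(|R|^2),\qquad B:=\chi\,(I-R)^{-1},
\]
with $B=0$ where $\chi=0$. Then $B$ is smooth, $\|B\|\le2\chi$, $\|\partial_{s,i}B\|\le C|\partial_{s,i}R|$, and $\E[1-\chi]\le8N^{-19}$. For a smooth function $\phi$, \eqref{Eq:Derivatives} and \eqref{Eq:Inverse} give
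\[
\chi\,\nabla\phi(X_t)\ =\ \sum_{s,i}BA_sv_{s,i}\ \partial_{s,i}\phi(X_t).
\]
Integrating by parts, and using $\partial_{s,i}v_{s,i}=0$, we obtain
\[
\E[\chi\,\nabla\phi(X_t)]=-\E\big[\phi(X_t)\,\Xi\big],\qquad\Xi:=BW+W',\qquad W':=\sum_{s,i}(\partial_{s,i}B)A_sv_{s,i}.
\]
Proposition \ref{Prop:Moments}, \eqref{Eq:DR} and $t\le CN^2$ show that $\E|W'|\lesssim N^{-7}$ and $\E|\Xi|\lesssim1$. Integrating along a one-parameter subgroup, we get for every $\xi\in\fg$
\begin{equation}\label{Eq:IBP}
\E[\chi\,\phi(e^\xi X_t)]-\E[\chi\,\phi(X_t)]\ =\ -\int_0^1\E\big[\phi(e^{u\xi}X_t)\,\langle\Xi,\xi\rangle\big]\,du.
\end{equation}
By approximation, this holds for every continuous $\phi$.

\medskip\noindent\emph{Smoothing.} Let $\kappa$ be the probability density on $G$ proportional to $\exp(-N^2\dist(\cdot,1))$. It is invariant under conjugation. By Bishop's comparison theorem, the distance to the identity under $\kappa\pi$ is stochastically dominated by its Euclidean counterpart, a Gamma variable of mean $1/N$. Define
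\[
f(x)\ :=\ \E\big[\chi\,\kappa(xX_t^{-1})\big].
\]
This function is positive, $\int f\,d\pi\le1$, and $\log f$ is $N^2$-Lipschitz. By \eqref{Eq:IBP},
\[
\|\Law(X_t)-f\pi\|_1\ \le\ \E[1-\chi]+\frac{\E|\Xi|}N\ \lesssim\ \frac1N.
\]
Since $\kappa(e^\xi xX_t^{-1})=\kappa(x(e^{-\xi}X_t)^{-1})$, formula \eqref{Eq:IBP} also shows that $f$ is $C^1$, with $\nabla f(x)=\E[\kappa(xX_t^{-1})\,\Xi]$. We split $\Xi$ into its two parts. We treat the first with the Cauchy--Schwarz inequality and the second with the Lipschitz bound on $\log f$:
\[
\mathcal I:=\int\langle\nabla\log f,\nabla f\rangle\,d\pi\ \le\ 2\sqrt{\mathcal I\ \E|W|^2}+N^2\,\E|W'|.
\]
Hence $\mathcal I\le4\,\E|W|^2+2N^2\,\E|W'|\lesssim1$.

Let $\sfb\ge36$ exceed all the exponents hidden in the symbols $\lesssim$ above, and put $\sfa:=\sfb+4$. Then $\mathcal I\le\ell^\sfb$, and $\|\Law(X_t)-f\pi\|_1\le\ell^\sfb/N\le\ell^{-4}$, which tends to zero. \qed

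\subsection{Proof of Theorem \ref{Th:Mixing}}

Let $t$ and $f$ be given by Theorem \ref{Th:Fisher}. Set $k:=\ell^{\sfa-3}$, and let $\varphi$ be the orthogonal projection of $\sqrt f$ onto $\cP_k$. Then
\[
\|\sqrt f-\varphi\|_{L^2}^2\ \le\ \frac1k\int|\nabla\sqrt f|^2\,d\pi\ \le\ \frac1\ell.
\]
Consequently $\|\Law(X_t)-\varphi^2\pi\|_1=o(1)$ and $\int\varphi^2\,d\pi=1+o(1)$.

Since the Ricci curvature of $G$ is $1/4$, the Bakry--\'Emery criterion shows that $e^{s\Delta}$ is a contraction from $L^2$ to $L^4$ for $s=2\log3$, see \cite[Sections 5.2 and 5.7]{BGL14}. Applying it to $e^{-s\Delta}\varphi\in\cP_k$, we get $\|\varphi\|_{L^4}\le9^k\|\varphi\|_{L^2}$. Thus $\|\varphi^2\|_{L^2}\le2\cdot81^k$, while $\varphi^2\in\cP_{4k}$ by \eqref{Eq:Casimir}.

Now run $u:=\lceil6k\,\tau(4k)\rceil$ further steps. They bring the density $\varphi^2$ within $L^2$ distance $2\cdot81^ke^{-6k}=o(1)$ of its mean, and they do not increase total variation. Hence $\tv(X_{t+u})=o(1)$. Finally, Assumption \ref{Ass} gives $u\le6N\ell^{-3}+1=o(\delta N)$, so that $t+u\le(1+2\delta)(1+\zeta)N/r$ for large $n$. \qed

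\subsection{Applications}

\subsubsection{Proof of Corollary \ref{Cor:Kac}}

For $t<N$, the law of $X_t$ is carried by finitely many smooth images of a $t$-dimensional torus, and these are null sets. So $\tv(X_t)=1$, which is the lower bound.

For the upper bound, take $r=1$ and let $V_e$ be the Lie algebra of $H_e$. Put $c:=1/(2\sfa+2)$ and $\delta:=n^{-2c}$. Our hypothesis implies $n^{-c}/N\le p_e\le n^c/N$.

The transition operator is $\sum_ep_eP_e$, where $P_e$ is the orthogonal projection of $L^2(\pi)$ given by averaging over $H_e$. In particular it is non-negative. For uniform weights, its spectral gap is $\frac{n+2}{2n(n-1)}$ by Maslen's theorem \cite{Mas03}. Comparing the forms $\sum_ep_e(I-P_e)$, we get $\tau(k)\le2n^{1+c}$ for all $k$. Therefore
\[
\ell^\sfa\,\tau(\ell^\sfa)\ \le\ 2n^{2-c}(\log n)^\sfa\ \le\ N.
\]
The lines $V_e$ are mutually orthogonal, and $D_+=D_-=\sum_ep_e\Pi_e$. Hence
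\[
\tau(4)\,|D_-|\,|D_+|\ =\ \tau(4)\sum_ep_e^2\ \le\ \frac{4n^{2c}}{n-1}\ \le\ \frac{\ell^2}n.
\]
So Assumption \ref{Ass} holds, and $\zeta=o(\delta)$. Theorem \ref{Th:Mixing} yields $\tmix(\varepsilon)\le(1+3\delta)N\le N+n^{2-c}$. \qed

\subsubsection{Proof of Corollary \ref{Cor:Circuits}}

Here $n=2^q$. Up to a scalar factor, the non-identity Pauli strings form an orthonormal basis of $\fg$. For an ordered pair $e$, let $G_e\simeq\PU(4)$ be the group of gates on $e$. Its Lie algebra $\fg_e$ is spanned by the $15$ strings with support contained in $e$. Let $\fg_e'$ be the span of the $9$ strings with support equal to $e$. Let $\fl$ be the span of all the $3q$ one-qubit strings.

For Haar gates, we take $H_e=G_e$, $y=1$ and $V_e=\fg_e'$. For CNOT gates, a step is $g=h\,\mathrm C_e\,h'$, where $\mathrm C_e$ is the CNOT with control $i$ and target $j$, and $h,h'$ are independent and Haar-distributed on the group $H_e$ of products of one-qubit gates on $e=(i,j)$. We take $y=\mathrm C_eh'$, and we let $V_e$ be spanned by the Pauli operators $\mathrm X_i,\mathrm Y_i,\mathrm Y_j,\mathrm Z_j$. Conjugation by $\mathrm C_e$ maps these four strings into $\fg_e'$, and it fixes all other one-qubit strings.

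\medskip\noindent\emph{Lower bound.} We recall the parameter count. Let $\mathfrak m_s:=\fl+\fg_{e_s}$ in the first model, and $\mathfrak m_s:=\fl+\Ad_{g_s}\fl$ in the second. In both cases, $\mathfrak m_s$ has dimension $3q+r$ and contains $\fl$ and $\Ad_{g_s}\fl$. For fixed labels, the range of the differential of $X_t$ with respect to the gate parameters is contained in $\sum_{s\le t}\Ad_{X_{s-1}}\mathfrak m_s$. Consecutive summands share the subspace $\Ad_{X_s}\fl$, so the rank is at most $3q+rt$. By Sard's theorem, $\tv(X_t)=1$ as long as $3q+rt<N$.

\medskip\noindent\emph{Relaxation time.} We use the theorem of Brand\~ao, Harrow and Horodecki \cite{BHH16}. It concerns a Haar gate $g$ on a uniformly chosen nearest-neighbor pair of a line of $q$ qubits. It states in particular that, for $j$ polynomially bounded in $q$, the operator $\E[g^{\otimes j}\otimes\bar g^{\otimes j}]$ has norm at most $1-1/(Cqj^{10})$ on the orthogonal complement of the invariant vectors. Averaging over all orderings of the qubits extends this bound to a uniformly chosen pair.

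An irreducible representation of $\PU(n)$ has a highest weight $\lambda_1\ge\dots\ge\lambda_n$ with zero sum, and it occurs in $g^{\otimes j}\otimes\bar g^{\otimes j}$ for $j=\frac12\sum_a|\lambda_a|$. Since $\sum_b|\lambda_a-\lambda_b|\ge n|\lambda_a|$, its Casimir eigenvalue is
\[
\frac1{2n}\Big(\sum_a\lambda_a^2+\sum_{a<b}(\lambda_a-\lambda_b)\Big)\ \ge\ \frac j2.
\]
For Haar gates and $k\ge1$ polynomially bounded in $q$, we conclude that
\begin{equation}\label{Eq:TauCircuit}
\tau(k)\ \le\ Cq\,k^{10}.
\end{equation}

For CNOT gates, let $T_e$ be the operator of convolution by $h\,\mathrm C_eh'$, which is self-adjoint, and let $P_e$ be the average over $G_e$. Three CNOT gates suffice to implement any element of $\PU(4)$ \cite{SMB04}. The product of three steps on $e$ is thus the image of a Haar measure under a real-analytic surjection, so it has a density with full support in $G_e$. On the mean-zero functions of $L^2(G_e)$, the operator $T_e^3$ is therefore compact and has no eigenvalue of modulus one. It follows that $\|T_e-P_e\|\le1-c_0$ in every unitary representation, for a numerical constant $c_0>0$. Hence
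\[
-(1-c_0)I\ \le\ T_e\ \le\ I-c_0(I-P_e).
\]
Averaging over $e$ shows that \eqref{Eq:TauCircuit} also holds in this model, with a larger $C$.

\medskip\noindent\emph{Overlaps.} In both models, $h\cdot\Pi_e$ is a projection onto a subspace of $\fg_e$, and $y^{-1}\cdot\Pi_e$ is a projection onto a subspace of $\fg'_e$. A given Pauli string belongs to $\fg_e$ with probability at most $2/q$, and to $\fg_e'$ with probability at most $1/\binom q2$. Thus $\|D_-\|\le2/q$ and $\|D_+\|\le1/\binom q2$. Both operators are non-negative with trace $r$, so $|D_\pm|^2\le r\|D_\pm\|$. By \eqref{Eq:TauCircuit},
\[
\zeta\ \le\ Cq\cdot q^{-1/2}\cdot q^{-1}\ =\ C/\sqrt q.
\]

\medskip\noindent\emph{Conclusion.} Take $\delta=q^{-1/2}$, so that $\ell=q^{3/2}\log2$. The first part of Assumption \ref{Ass} follows from \eqref{Eq:TauCircuit}. For the second part, \eqref{Eq:Small} gives
\[
\tau(4)\,|\sP_0D_-|\,|\sP_0D_+|\ \le\ Cq/n\ \le\ \ell^2/n.
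\]
Theorem \ref{Th:Mixing} now gives the upper bound on $\tmix(\varepsilon)$. Finally, the set of unitaries that can be reached in $t$ steps has Haar measure at least $1-\tv(X_t)$, which proves the last assertions. \qed

\end{document}
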